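\documentclass{amsart}
\usepackage{amssymb}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\pa{\partial}
\newcommand\CI{{\mathcal C}^{\infty}}
\newcommand\CIc{{\mathcal C}^{\infty}_{c}}
\newcommand\dCI{\dot{\mathcal C}^{\infty}}
\newcommand\cS{\mathcal S}
\newcommand\cL{\mathcal L}
\newcommand\HP{\operatorname{HP}}
\newcommand\HPu{\operatorname{HP}_{\mathrm u}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Td{\operatorname{Td}}
\newcommand\ch{\operatorname{ch}}
\newcommand\tch{\widetilde{\operatorname{ch}}}
\newcommand\Ind{\operatorname{Ind}}
\newtheorem{theorem}{Theorem}
\newtheorem*{Itheorem}{Index Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Cyclic cohomology of Lie groupoids]
{Cyclic cohomology of Lie groupoids and the index on manifolds with corners}
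\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic cyclic cohomology of the convolution algebra of a Lie groupoid,
localized at the units, is shown to be the cohomology of the classifying space
whenever the latter has a finite dimensional model. No regularity is required
of the orbits or of the isotropy groups. The resulting cocycles are evaluated
on the indices of elliptic operators, which carries Connes' higher index
theorem over from foliations to these groupoids. On a manifold with corners
with a Lie structure at infinity, the same method gives a formula of
Atiyah-Patodi-Singer type for fully elliptic pseudodifferential operators. Its
interior term is the Atiyah-Singer integral, and its boundary term is a cyclic
cocycle evaluated on normal operators.
\end{abstract}
\maketitle

\section*{Introduction}

The cyclic cocycles on the algebra of symbols of a closed manifold were
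determined by Wodzicki and by Brylinski and Getzler \cite{BG}. Melrose and
Nistor \cite{MN} made the corresponding computation for the cusp algebra of a
manifold with boundary. From it they obtained a pseudodifferential form of the
theorem of Atiyah, Patodi and Singer \cite{APS}. The new feature in the
presence of a boundary is the algebra of smoothing operators `at infinity'. In
the cusp case this is, up to Morita equivalence, the convolution algebra of the
line, and the eta invariant of \cite{Me} is a regularization of its winding
number cocycle.

For any other geometry at infinity the line is replaced by a Lie groupoid
\cite{NWX,ALN}. To continue the program of \cite{MN} one must therefore find
the cyclic cocycles on the convolution algebra $\CIc(G)$ of a Lie groupoid
$G\rightrightarrows M,$ and evaluate them on indices. When the isotropy groups
are discrete this is well understood. Connes \cite[Chapter III]{Co} associates
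a cocycle to each cohomology class of $BG$ and proves an index theorem for it,
and the cyclic groups are computed in \cite{BN,CrM}. These arguments pass to an
\'etale groupoid, which is impossible once some isotropy group has positive
dimension. For general $G,$ Pflaum, Posthuma and Tang \cite{PPT} proved an
index theorem for the cocycles defined by differentiable groupoid cohomology.
Those cocycles do not differentiate their arguments, so they do not include
the transverse fundamental class of a foliation.

We work with the cochains which are integrals, over the set $g_0\cdots g_k=1,$
of derivatives of the arguments. Let $\HPu^*(G)$ be their periodic cyclic
cohomology. Suppose that $G$ acts freely and properly on a manifold
$Z\to M$ with contractible fibres, so that $BG=Z/G.$ The main result,
Theorem~\ref{T2}, is an isomorphism
\begin{equation}
\Phi:H^*(BG;o)\overset{\simeq}\longrightarrow\HPu^*(G),
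\label{I1}\end{equation}
where $o$ is an orientation system, together with the formula
\begin{equation}
\langle\Phi(c),\Ind P\rangle=
\int_{A^*}\iota^*c\wedge\Td(A\otimes\CC)\wedge\ch\sigma(P)
\label{I2}\end{equation}
for every elliptic operator $P$ on $G.$ Here $A$ is the Lie algebroid and
$\iota:M\to BG$ is the classifying map. The rank of the anchor may vary in any
way. When the action on $Z$ is not free, Theorem~\ref{T1} still gives
\begin{equation}
\HPu^*(G)\simeq\HPu^*\big((G\ltimes Z)\ltimes T_vZ\big),
\label{I3}\end{equation}
with $T_vZ$ the vertical tangent bundle. For proper $Z$ this is the
Baum-Connes statement for $\HPu^*.$ It is a groupoid counterpart of the
theorems of Elliott, Natsume and Nest \cite{ENN} and of Nistor \cite{Ni} on
crossed products by $\RR$ and by algebraic groups.

The proof plays two filtrations against each other. For the filtration by the
number of derivatives, the Hochschild complex becomes the cochain complex of
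the cotangent groupoid $T^*G.$ For the filtration by homogeneity in the
adiabatic limit, it becomes the Hochschild complex of the commutative algebra
of functions on $A^*.$ The second description removes negative homogeneities
from the periodic theory. The first, with a van Est argument, removes all the
positive ones at once. We use the results of Crainic \cite{Cr} on
differentiable cohomology, in the homogeneous form considered by Cabrera and
Drummond \cite{CD}. The use of the Euler derivation is due to Goodwillie
\cite{Go} and Block \cite{Bl}. The evaluation of cocycles in the adiabatic
limit goes back to \cite{CM,Co}; see also \cite{CR,PPT}.

We then return to the problem of \cite{MN}. Let $X$ be a compact manifold with
corners, and let $G\rightrightarrows X$ be the pair groupoid over the interior.
We show that the operator trace is cohomologous to a cochain which has the Todd
form as its adiabatic limit and diverges at most logarithmically at $\pa X.$
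The coboundary of its finite part is a cocycle $\chi$ which sees only normal
operators. For a fully elliptic pseudodifferential operator this gives
\begin{equation}
\Ind P=\int_{A^*}\Td(A\otimes\CC)\wedge\ch\sigma(P)-\tfrac12\eta(P),
\label{I4}\end{equation}
where $\eta(P)$ is the integral of $\chi$ along a path from the principal
symbol over $\pa X$ to the invertible normal operator. No hypothesis on $BG$
is needed here. If $\pa X$ is smooth and $Z$ exists, then $\chi$ represents the
fundamental class $\pm\Phi(1)$ of the boundary groupoid. So the boundary
cocycle depends, up to cohomology, only on that groupoid and its orientation.

Formula \eqref{I4} covers in particular the fibred corner operators of
\cite{DLR} on stratified spaces of any depth. Earlier results treat particular
calculi \cite{MN,LM,MR,AM,CLM}, or Dirac operators, with a correction term
defined by a renormalized heat trace over all of $X$ \cite{BS}. Writing an
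index as a relative cyclic pairing follows \cite{LMP,MoP}.

There are three limitations. We do not compute the contribution to cyclic
cohomology of loops other than units. We do not extend $\Phi(c)$ to
$C^*$-algebras. Finally, \eqref{I4} requires a parametrix in a smooth algebra
as in Definition~\ref{D3}. This excludes the slowly decaying parametrices of
the edge calculus, although \eqref{I1} and \eqref{I2} apply to its groupoid.

The cochains are introduced in Section~\ref{S1}, and the two filtrations in
Sections~\ref{S2} and \ref{S3}. The isomorphism \eqref{I3} is proved in
Section~\ref{S4}, and \eqref{I1} and \eqref{I2} in Section~\ref{S5}. The
cocycle $\chi$ is constructed in Section~\ref{S6}, and the index formula is
derived in Section~\ref{S7}. The appendix lists the standard facts on cyclic
cohomology which are used.

\section{Differentiable cochains\label{S1}}

Groupoids are Hausdorff and second countable. Until Section~\ref{S6} they have
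no boundary. We allow $M$ to be a finite disjoint union of manifolds of
different dimensions. The range and source maps are $r$ and $s.$ A positive
density on the fibres of $A$ fixes a Haar system, and hence the convolution
product on $\CIc(G).$ Consider the closed submanifold
\[
N_k(G)=\{(g_0,\dots,g_k)\text{ composable};\ g_0\cdots g_k\in M\}
\subset G^{k+1}.
\]
The projection to $(g_1,\dots,g_k)$ identifies it with the $k$th space of the
nerve.

\begin{definition}
The space $D^k_p(G)$ consists of the multilinear forms
\[
\varphi(a_0,\dots,a_k)=\int_{N_k(G)}T(a_0\otimes\dots\otimes a_k),
\qquad a_i\in\CIc(G),
\]
where $T$ is a differential operator of order at most $p$ from functions on
$G^{k+1}$ to densities on $N_k(G).$ Set $D^k=\bigcup_pD^k_p.$
\end{definition}

Locally, integration by parts gives $\varphi$ a unique {\em normal form}, in
which only derivatives transversal to $N_k$ appear.

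Cyclic permutation of the arguments preserves $D^k_p.$ The substitution of a
product for one argument maps $D^k_p$ to $D^{k+1}_p.$ Indeed, the product is
restriction to the composable pairs followed by push-forward under
multiplication. Multiplication is a submersion, so vector fields lift along it,
and the inverse image of $N_k$ is $N_{k+1}.$

It follows that $C^k(G)=D^k\oplus D^{k-1}$ is a subcomplex of the $(b,B)$
complex of $\CIc(G).$ The second summand records the values of a cochain when
$a_0$ is the adjoined unit. We define
\[
\HPu^*(G)=\HP^*(C(G)).
\]
Its elements are represented by continuous periodic cyclic cocycles on
$\CIc(G).$ The cocycles of \cite{PPT} are of order $p=0.$

\section{The cotangent groupoid\label{S2}}

The cotangent bundle is a Lie groupoid $T^*G\rightrightarrows A^*$
\cite[\S11.3]{Ma}. Its units form the conormal bundle of $M.$ Covectors
$\xi_0,\dots,\xi_k$ over a composable string are composable exactly when
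$\sum\xi_i(X_i),$ for composable tangent vectors $X_i,$ depends only on the
product $X_0\cdots X_k.$ The resulting covector is $\xi_0\cdots\xi_k.$ Scalar
multiplication acts by groupoid homomorphisms. We also need the natural
representation of $G,$ and hence of $T^*G,$ on the line bundle
$\cL=|\Lambda^{\mathrm{top}}T^*M|\otimes|\Lambda^{\mathrm{top}}A|$ \cite{ELW}.

Let $\Sigma^k_p$ be the space of smooth $k$-cochains of $T^*G$ with values in
$\cL$ which are homogeneous polynomials of degree $p$ on the fibres of
$N_k(T^*G)\to N_k(G).$ It is a natural direct summand of the complex of all
smooth cochains, the projection being the $p$th term of the Taylor series at
the zero section.

\begin{lemma}\label{L1}
The principal symbol gives an isomorphism $D^k_p/D^k_{p-1}\simeq\Sigma^k_p.$
Under it $b$ becomes the groupoid coboundary, and the $b'$ complex is
contractible.
\end{lemma}

\begin{proof}
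A vector is tangent to $N_k(G)$ when it is composable and its product is
tangent to $M.$ By the description above, the conormal bundle of $N_k(G)$ in
$G^{k+1}$ is therefore $N_k(T^*G).$ So a principal symbol is a polynomial on
$N_k(T^*G)$ with values in the densities on $N_k(G).$

Parametrize $N_k(G)$ by $m=r(g_0)$ and the points
$y_i=g_0\cdots g_{i-1}\in r^{-1}(m),$ $1\le i\le k.$ Dividing by the Haar
densities of the $k+1$ arguments leaves a section of $\cL_m.$ Substituting
$a_{i-1}a_i$ for an argument introduces one more integration $dy_i.$ It pulls
the symbol back under the map of conormal bundles which multiplies $\xi_{i-1}$
and $\xi_i.$ The last term of $b$ does the same, but also changes the base
point $m,$ and the resulting change of densities is the definition of the
action on $\cL.$ Thus the terms of $b$ are the cofaces of the nerve of $T^*G.$

The operator $b'$ omits the last coface. It is therefore contracted, up to
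sign, by pull-back under $(\xi_0,\dots,\xi_k)\mapsto(\xi_0,\dots,\xi_k,1).$
\end{proof}

Crainic \cite[Theorem 1]{Cr} shows that a Morita equivalence of Lie groupoids
induces an isomorphism on smooth groupoid cohomology, with coefficients in any
representation.

\begin{lemma}\label{L2}
If $U\subset M$ is open and meets every orbit, then restriction gives an
isomorphism $\HPu^*(G)\simeq\HPu^*(G|_U).$
\end{lemma}

\begin{proof}
The inclusion of $T^*(G|_U)$ in $T^*G$ is a Morita equivalence. So restriction
is a quasi-isomorphism on each $\Sigma^*_p.$ By Lemma~\ref{L1} and induction on
$p,$ it is a quasi-isomorphism on $(C,b).$
\end{proof}

For a surjective submersion $f:M'\to M,$ let $G[M']=M'\times_MG\times_MM'$ be
the pulled back groupoid. Applying the lemma twice to $G[M\sqcup M']$ gives an
isomorphism $f^*:\HPu^*(G)\to\HPu^*(G[M']).$

\section{Weights\label{S3}}

Let $K\subset G$ be a closed Lie subgroupoid of codimension $q$ which contains
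all the units. The basic case is $K=M.$ The quotient $V$ of the two Lie
algebroids is a representation of $K.$ Deformation to the normal cone \cite{DS}
gives a smooth family of Lie groupoids
\[
G_t=G\quad(t>0),\qquad G_0=K\ltimes V.
\]
If $K=\{v=0\}$ in local coordinates $(y,v),$ then the point $(y,v)$ of $G_t$ is
the point $(y,tv)$ of $G.$ The map $a\mapsto t^{-q}a$ is an algebra isomorphism
from $\CIc(G_t)$ to $\CIc(G).$ Let $\varphi_t$ be the cochain on $G_t$ which
corresponds to $\varphi\in C(G).$

We say that $\varphi\in F_w$ if $\varphi_t(a)=O(t^w)$ for all arguments $a$
which are smooth and compactly supported on the total space of the family. The
{\em leading term} is then $\lim t^{-w}\varphi_t.$ The $F_w$ form a decreasing
filtration by subcomplexes, and we write $\gr_w=F_w/F_{w+1}.$

\begin{lemma}\label{L3}
The filtration is exhaustive. The leading term identifies $\gr_w$ with the
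subcomplex of $C(G_0)$ which is homogeneous of weight $w$ under the dilations
of $V.$ If $w\ne0$ then $\HP^*(\gr_w)=0.$ In particular
$\HPu^*(G)=\HP^*(F_0).$
\end{lemma}

\begin{proof}
The submanifolds $K^{k+1}$ and $N_k(G)$ meet cleanly in $N_k(K).$ So there are
local coordinates $(y',y'',v',v'')$ on $G^{k+1},$ with $v'\in\RR^{kq}$ and
$v''\in\RR^q,$ in which they are $\{v'=0,\,v''=0\}$ and $\{y''=0,\,v''=0\}.$ If
the $c_{\alpha\beta}$ are the coefficients of the normal form of $\varphi,$
then
\begin{equation}
\varphi_t(a)=\sum_{\alpha,\beta}t^{-q-|\beta|}\int c_{\alpha\beta}(y',tv')\,
(\pa_{y''}^\alpha\pa_{v''}^\beta a)(y',0,v',0)\,dy'dv'.
\label{E1}\end{equation}
Hence $\varphi\in F_w$ exactly when each $c_{\alpha\beta}$ vanishes to order
$w+q+|\beta|$ at $v'=0.$ In particular $D^k_p\subset F_{-q-p}.$ The leading
term is given by the Taylor coefficients of that order, and these can be
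prescribed by using a partition of unity.

The dilations of $V$ are automorphisms of $G_0.$ They are generated by the
derivation $E=v\cdot\pa_v+q$ of $\CIc(G_0),$ and $L_E=-w$ on $\gr_w.$ The
homotopy $\iota_E$ of \eqref{A1} preserves $\gr_w,$ so $\HP^*(\gr_w)=0$ for
$w\neq0.$ The last statement follows by taking the union over $w<0.$
\end{proof}

Let $o$ be the orientation system of $A\oplus TM.$ Its pull-back is that of the
manifold $A^*.$ If $K=M$ then $G_0=A,$ and the Fourier transform
$a\mapsto\hat a$ turns convolution into the product of functions on $A^*.$ For
a form $\omega$ on $M$ of degree $\dim G-k,$ with values in $o,$ set
\begin{equation}
\varphi_\omega(a_0,\dots,a_k)=\gamma_k\int_{A^*}\omega\wedge
\hat a_0\,d\hat a_1\wedge\dots\wedge d\hat a_k.
\label{E2}\end{equation}
The constants $\gamma_k\ne0$ are fixed so that, for closed $\omega,$ the
pairing with an idempotent $e,$ or with a loop of idempotents, is
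$\int\omega\wedge\ch\hat e.$

\begin{lemma}\label{L4}
If $K=M$ then $\omega\mapsto\varphi_\omega$ induces an isomorphism
$H^*(M;o)\simeq\HP^*(\gr_0).$
\end{lemma}

\begin{proof}
The Fourier transform identifies $\gr_0$ with the dilation-invariant part of
$C(W),$ where $W=A^*$ is regarded as a groupoid with only units. Apply
Lemma~\ref{L1} to $W.$ Its cotangent groupoid is a bundle of vector groups. The
polynomial cochains of degree $p$ on a vector group have cohomology only in
dimension $p,$ where it consists of the alternating $p$-linear forms. Hence the
$b$-cohomology in dimension $k$ consists of the invariant sections of
$\Lambda^kTW$ tensored with the density bundle. These are the invariant twisted
forms of degree $\dim W-k,$ and they are represented by \eqref{E2}. This is the
Hochschild-Kostant-Rosenberg theorem.

Smooth dilation-invariant forms on $A^*$ are pulled back from $M.$ By Stokes'
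theorem, $B\varphi_\omega$ is a non-zero multiple of $\varphi_{d\omega}.$
\end{proof}

For every Lie groupoid, Lemmas~\ref{L3} and \ref{L4} define a map
\begin{equation}
\kappa_G:\HPu^*(G)=\HP^*(F_0)\longrightarrow\HP^*(\gr_0)=H^*(M;o).
\label{E3}\end{equation}

\section{Contractible fibres\label{S4}}

Lemma~\ref{L3} does not show that $\HP^*(F_1)$ vanishes, since the filtration
is neither finite nor separated. The global topology of $G$ enters at this
point. The right action of $K$ on $G$ is free and proper, so $G/K$ is a
manifold and $r:G/K\to M$ is a submersion.

\begin{proposition}\label{P1}
If the fibres of $G/K\to M$ are contractible then $(F_1,b)$ is acyclic.
Consequently $\HPu^*(G)\simeq\HP^*(\gr_0).$
\end{proposition}

\begin{proof}
The spaces $\Sigma^k_p$ are defined for each $G_t.$ Filter the space at $t=1$
by saying that a section lies in $F_w$ if its transport to $G_t,$ multiplied by
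$t^{-w},$ extends smoothly to $t=0.$ By \eqref{E1} and a partition of unity,
\[
F_1D^k_p/F_1D^k_{p-1}\simeq F_1\Sigma^k_p.
\]
The contraction of $b'$ in Lemma~\ref{L1} is smooth in $t,$ so it preserves
$F_1.$ It therefore suffices to show that $(F_1\Sigma^*_p,b)$ is acyclic for
each $p.$

Put $Z=G/K.$ Let $\Sigma^{k,j}_p$ be the space of vertical $j$-forms on
$N_k(T^*G)\times_MZ$ which take values in $\cL$ and are polynomials of degree
$p$ in the covectors. This is a double complex. One differential is the de Rham
differential on the fibres of $Z.$ The other is the coboundary of the action
groupoid of $T^*G$ on $A^*\times_MZ,$ with coefficients in
$\Lambda^jT_v^*Z\otimes\cL.$ Over the unit section of $Z,$ this action groupoid
restricts to $T^*G|_K.$ Let $\Xi^{*,j}_p$ be the complex of polynomial cochains
of degree $p$ on $T^*G|_K,$ with coefficients in $\Lambda^jV^*\otimes\cL.$
Pull-back and restriction give maps
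\begin{equation}
\Sigma^*_p\longrightarrow\operatorname{Tot}\Sigma^{*,*}_p,\qquad
\Sigma^{*,j}_p\longrightarrow\Xi^{*,j}_p.
\label{E4}\end{equation}

Both maps are quasi-isomorphisms. For the first, the vertical de Rham complex
of a submersion with contractible fibres resolves the sections of any bundle
over the base \cite{Bu}. For the second, the inclusion of $T^*G|_K$ in the
action groupoid is a Morita equivalence, so Crainic's theorem applies.

The same constructions can be made for $K\subset G_t,$ smoothly in $t,$ and so
all the complexes in \eqref{E4} are filtered as above. In local coordinates
$v$ and $dv$ have weight $1,$ the covector dual to $v$ has weight $-1,$ and a
frame of $\cL$ has weight $-q.$ Thus $F_{-q-p}$ is the whole complex. By
Taylor's formula, $\gr_w$ is the homogeneous part of weight $w$ of the
corresponding complex for $G_0.$

The fibres of $G_0/K=V$ are contractible, so the maps \eqref{E4} are also
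quasi-isomorphisms for $G_0.$ They remain so on each homogeneous part. Indeed,
the projection onto such a part is a Laurent coefficient of the action of the
dilations, and so commutes with all the maps involved. Hence the maps
\eqref{E4} are quasi-isomorphisms on the quotients by $F_1,$ which have finite
filtrations. By the five lemma they are quasi-isomorphisms on $F_1.$

An element of $\Xi^{k,j}_p$ is a section of a bundle over $N_k(K),$ so it
involves none of the variables $v.$ This bundle has local frames of weights
$j-q-|\beta|,$ and $j\le q.$ Therefore $F_1\Xi^{*,j}_p=0.$ It follows in turn
that $F_1\Sigma^{*,j}_p,$ $F_1\operatorname{Tot}\Sigma^{*,*}_p$ and
$F_1\Sigma^*_p$ are acyclic.
\end{proof}

\begin{theorem}\label{T1}
If the fibres of $G/K\to M$ are contractible then
$\HPu^*(G)\simeq\HPu^*(K\ltimes V).$ In particular \eqref{I3} holds for every
$G$-manifold $Z$ for which $Z\to M$ is a surjective submersion with
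contractible fibres. If the fibres of $r:G\to M$ are contractible, then
$\kappa_G$ is an isomorphism.
\end{theorem}

\begin{proof}
Proposition~\ref{P1} applies both to $K\subset G$ and to $K\subset K\ltimes V,$
and the two pairs have the same $\gr_0.$ For \eqref{I3}, replace $G$ by $G[Z]$
using Lemma~\ref{L2}, and take $K=G\ltimes Z.$ Then $G[Z]/K=Z\times_MZ$ and
$V=T_vZ.$ The last statement is Proposition~\ref{P1} for $K=M.$
\end{proof}

\section{Higher indices\label{S5}}

Let $\Psi^*(G)$ be the algebra of classical pseudodifferential operators on $G$
with compactly supported kernels \cite{NWX,MP}. When $M$ is not compact,
elliptic operators are taken to be bundle isomorphisms outside a compact set.
Their symbols represent all of $K^0_c(A^*).$ An elliptic operator has an index
in $K_0(\CIc(G)),$ given by \eqref{A3}. Odd cocycles will be paired with
families of operators parametrized by a circle, and integrals are then also
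taken over the circle.

\begin{lemma}\label{L5}
For any Lie groupoid, any $\varphi\in\HPu^*(G)$ and any elliptic $P,$
\[
\langle\varphi,\Ind P\rangle=\int_{A^*}\kappa_G(\varphi)\wedge\ch\sigma(P).
\]
\end{lemma}

\begin{proof}
Take $K=M$ and represent $\varphi$ in $F_0.$ The Lie algebroids of the $G_t$
all have the underlying bundle $A.$ Choose a smooth family of operators $P_t$
on $G_t,$ $0\le t\le1,$ with symbol $\sigma(P)$ and with $P_1=P.$ With a smooth
family of parametrices, \eqref{A3} gives a smooth family of idempotents $e_t.$
The Fourier transform $\hat e_0$ represents $\sigma(P)$ \cite{MP}.

For $t>0$ the $e_t$ form a smooth path over the fixed algebra $\CIc(G),$ so
$\langle\varphi_t,e_t\rangle$ is constant. As $t\to0$ it converges to the
pairing of the leading term with $e_0,$ which is the stated integral.
\end{proof}

We orient cotangent bundles so that the Atiyah-Singer formula has no sign. For
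a surjective submersion $f:M'\to M$ with vertical bundle $T_f,$ the algebroid
of $G[M']$ is $A'\simeq f^*A\oplus T_f.$ This convention then identifies its
orientation system with $f^*o.$

\begin{proposition}\label{P2}
For any Lie groupoid and any $\varphi\in\HPu^*(G),$
\[
\kappa_{G[M']}(f^*\varphi)=f^*\kappa_G(\varphi)\wedge\Td(T_f\otimes\CC).
\]
\end{proposition}

\begin{proof}
Put $M''=M\sqcup M',$ and filter $C(G[M''])$ by means of the subgroupoid
$K=M''\times_MM''.$ The limiting groupoid is $A[M''].$ By Lemmas~\ref{L2} and
\ref{L3} there is a cocycle in $F_0$ whose restrictions to $M$ and $M'$
represent $\varphi$ and $f^*\varphi.$ Let $\varphi_0$ be its leading term. The
restriction of $K$ to $M$ consists of units, so the restriction of $\varphi_0$
to $A$ has class $\kappa_G(\varphi).$

Let $\sigma\in K^0_c(A'^*).$ As in the preceding proof, choose a smooth family
$P_t$ with symbol $\sigma$ on this deformation of $G[M'].$ Then
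\[
\int_{A'^*}\kappa_{G[M']}(f^*\varphi)\wedge\ch\sigma
=\langle f^*\varphi,\Ind P_1\rangle=\langle\varphi_0,\Ind P_0\rangle.
\]

The coefficients of $\varphi_0$ are polynomial along $A.$ So it extends to
kernels which are Schwartz along $A$ and compactly supported over $K.$ After
Fourier transformation these are the families, over $A^*,$ of smoothing
operators on the fibres of $M''\to M.$ They form an algebra which is closed
under holomorphic functional calculus, and the inclusion of the corner over $M$
identifies its $K$-theory with $K^*_c(A^*).$ Under this identification
$\Ind P_0$ is the index of a family of elliptic operators, with symbol
$\sigma,$ on the fibres of $M'\times_MA^*\to A^*.$

By the index theorem for families (\cite{AS}, or \cite{CS} for a general
submersion), the Chern character of this index is the fibre integral of
$\Td(T_f\otimes\CC)\wedge\ch\sigma.$ Thus
\[
\langle\varphi_0,\Ind P_0\rangle=
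\int_{A'^*}f^*\kappa_G(\varphi)\wedge\Td(T_f\otimes\CC)\wedge\ch\sigma.
\]
The same holds for $K^1_c(A'^*),$ with a circle of parameters. The classes
$\ch\sigma$ span $H^*_c(A'^*),$ so Poincar\'e duality completes the proof.
\end{proof}

\begin{definition}
A {\em finite dimensional model} for $G$ is a manifold $Z,$ with a free and
proper action of $G,$ for which $f:Z\to M$ is a surjective submersion with
contractible fibres.
\end{definition}

The quotient $\pi:Z\to Y=Z/G$ is then a classifying space $BG.$ The map
$\iota$ is $\pi$ composed with a homotopy inverse of $f.$ The groupoid
$G_Y=(Z\times_MZ)/G\rightrightarrows Y$ satisfies $G_Y[Z]\simeq G[Z].$ Its
orientation system on $Y$ is again denoted $o.$

\begin{theorem}\label{T2}
If $G$ has a finite dimensional model, then there is an isomorphism
$\Phi:H^*(BG;o)\to\HPu^*(G)$ for which \eqref{I2} holds for all classes $c$
and all elliptic operators $P.$ It takes classes of degree $j$ to cocycles of
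parity $j+\dim G.$
\end{theorem}

\begin{proof}
The range fibres of $G_Y$ are the fibres of $f,$ so $\kappa_{G_Y}$ is an
isomorphism by Theorem~\ref{T1}. With $A_Y$ the algebroid of $G_Y,$ set
\[
\Phi(c)=(f^*)^{-1}\pi^*\kappa_{G_Y}^{-1}\big(c\wedge\Td(A_Y\otimes\CC)\big).
\]
This is an isomorphism by Lemma~\ref{L2}. Proposition~\ref{P2} says that
$\kappa_G\wedge\Td(A\otimes\CC)^{-1}$ commutes with pull-back. Applying this to
$\pi$ and to $f$ gives $\kappa_G(\Phi(c))=\iota^*c\wedge\Td(A\otimes\CC).$ Now
\eqref{I2} follows from Lemma~\ref{L5}.
\end{proof}

One may take $Z=G$ whenever the range fibres are contractible. This is so if
they are simply connected, the orbits are aspherical and the isotropy Lie
algebras are solvable, however singular the orbit foliation may be. Indeed, the
homotopy sequence shows that the isotropy groups then have simply connected,
and hence contractible, components.

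One may take $Z=M\times S$ if there is a homomorphism $h$ from $G$ to a
contractible Lie group $S$ such that $(r,s,h)$ is injective and proper; compare
\cite{CLM}. For the b and cusp groupoids of a manifold with connected boundary,
$h$ is $\log(x/x')$ and $1/x-1/x'$ respectively. For the fibred cusp and edge
groupoids, embed the base of the boundary fibration in $\RR^N,$ and use
$S=\RR^{N+1}$ and $S=\RR^N\rtimes\RR^+.$

Some hypothesis is necessary. If $G$ is the circle group then $K_1$ of its
convolution algebra vanishes, so no cocycle satisfies \eqref{I2} with $c=1.$

\section{Index cocycle\label{S6}}

Now let $X$ be a compact connected manifold with corners, with a defining
function $x_H$ for each boundary hypersurface $H.$ Let $G\rightrightarrows X$
be a Lie groupoid with corners which is the pair groupoid over the interior
$X^\circ.$ Both $x_H\circ r$ and $x_H\circ s$ are to be defining functions for
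$G_H=G|_H,$ and we write $x_H$ for the first. The sections of $A$ form a Lie
structure at infinity in the sense of \cite{ALN}. We assume that the Haar
density, regarded as a density on $X^\circ,$ is the product of a smooth density
on $X$ and integral powers of the $x_H.$

Parametrices of Fredholm operators are rarely compactly supported on $G,$ so a
larger algebra is needed. Below, $x^z=\prod_Hx_H^{z_H}.$

\begin{definition}\label{D3}
Let $\cS$ be a Fr\'echet algebra of operators on $\dCI(X),$ with continuous
inclusions of kernels $\CIc(G)\subset\cS\subset\CI(G).$ It is {\em admissible}
if the following hold.
\begin{enumerate}
\item There are $\rho_m\in\CIc(G)$ such that the pointwise products $\rho_ma$
converge to $a$ in $\cS,$ for each $a\in\cS.$
\item $\cS$ is a bimodule over $\Psi^*(G),$ and the operator $x^{-z}ax^z$ is an
entire function of $z$ with values in $\cS,$ for each $a\in\cS.$
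\item For each $H$ there is a b-vector field $E_H$ on $G$ which is tangent to
the units, is equal to $x_H\pa_{x_H}$ over $G_H,$ and is such that
$x^{-z}E_Hx^z$ preserves $\cS$ for all $z.$
\end{enumerate}
\end{definition}

In the cusp, fibred cusp and fibred corner calculi \cite{MN,MM,DLR}, $G$ is the
complement of certain boundary hypersurfaces in a compact double space. The
operators of order $-\infty$ have kernels which vanish to infinite order at
these hypersurfaces. They form an admissible algebra, with the $E_H$ taken to
be b-vector fields on the double space. Every operator in these calculi with
invertible symbol and normal operators has a parametrix with remainders in
$\dCI(X^2).$

Let $\cS_\pa$ be the algebra of normal operators, that is, of restrictions of
elements of $\cS$ to $\pa G.$ Call a kernel {\em flat} if its Taylor series
vanishes on $\pa G.$ By (1) and the continuity of the product, the flat kernels
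form an ideal, as do the kernels vanishing on $\pa G.$

For an integral multi-index $j=(j_H),$ let $C_j$ be the space of cochains on
the interior groupoid whose components are finite sums of terms
\begin{equation}
\int_{N_k(G)}x^j(\log x)^l\,T(a_0\otimes\dots\otimes a_k)\,\mu.
\label{E5}\end{equation}
Here $T$ is a b-differential operator on $G^{k+1}$ with coefficients in
$\CI(N_k(G)),$ and $\mu$ is a smooth b-density. Since b-vector fields lift
along multiplication, $C_j$ is a subcomplex. Normal forms are obtained as
before, using b-vector fields, so \eqref{E1} holds up to the boundary. From now
on $F_w$ refers to $K=X.$ The operator trace is an element $\Tr\in C^0_j$ for
some $j\le0.$

Call a cochain {\em constructible} if it is obtained from compactly supported
elements of the $C_j$ by finitely many of the following operations: linear
combination, cyclic permutation, substitution of a product, and application of
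some $E_H$ to an argument.

\begin{lemma}\label{L6}
If $\theta$ is constructible then $\theta(x^{z_0}a_0,\dots,x^{z_k}a_k)$ extends
meromorphically from large $\operatorname{Re}\sum z_i,$ with values in the
continuous multilinear forms on $\cS.$ It is entire if some $a_i$ is flat.
\end{lemma}

\begin{proof}
For a compactly supported cochain \eqref{E5} this follows from Taylor's formula
at the boundary, even on $\CI(G).$ The property is preserved by $E_H$ because
of (3). It is preserved by products because of (2) and the identity
$(x^za)(x^{z'}a')=x^{z+z'}(x^{-z'}ax^{z'})a'.$
\end{proof}

Fix a connection on $A,$ and let $\tau$ be the resulting Todd form of
$A\otimes\CC.$ Write $\varphi_\tau$ in \eqref{E2} as an integral over $N_k(A),$
without integrating by parts on $X.$ Transplant the integrand to $N_k(G)$ by a
tubular neighborhood of the units and a cutoff. This gives a compactly
supported cochain $\varphi^\tau\in C_0\cap F_0$ whose integrand is a smooth
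density. So $\varphi^\tau$ is defined on all smooth kernels, and on these
$\varphi^\tau_t\to\varphi_\tau$ as $t\to0.$

\begin{proposition}\label{P3}
There are constructible cochains $\Theta$ and $\theta,$ with
$\theta\in C_0\cap F_1,$ such that on flat kernels
\begin{equation}
\Tr+(b+B)\Theta=\varphi^\tau+\theta.
\label{E6}\end{equation}
\end{proposition}

\begin{proof}
We first obtain \eqref{E6} with $\theta\in C_j\cap F_1$ for some $j\le0.$ Let
$R=\CI(X)[x_H^{-1},\log x_H].$ The proofs of Lemmas~\ref{L3} and \ref{L4} use
only Taylor expansion in $v,$ the homotopy $\iota_E$ and fibrewise linear
algebra. So they apply to cochains with coefficients in $R,$ and leading terms
can be lifted with compact support. After subtracting finitely many
coboundaries of such lifts from $\Tr,$ we reach a cocycle in $F_0$ with leading
term $\varphi_\omega,$ where $\omega$ is a closed form with coefficients in
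$R.$

By Proposition~\ref{P2}, applied to the map from $X^\circ$ to a point,
$[\omega]=[\tau]$ in $H^*(X^\circ).$ Integration in any $x_H$ preserves $R$
locally. So forms with coefficients in $R$ satisfy the Poincar\'e lemma at
every point of $X,$ and they compute $H^*(X)=H^*(X^\circ).$ Thus
$\omega-\tau$ has a primitive with coefficients in $R.$ One more coboundary
makes the leading term $\varphi_\tau,$ which gives \eqref{E6} with
$\theta\in C_j\cap F_1.$

It remains to raise $j$ to $0.$ Suppose that $j_H<0,$ put $E=E_H,$ and let $j'$
be $j$ with $j_H$ increased by one. We use two properties of $E.$

First, the b-normal vector field $x_H\pa_{x_H}$ is intrinsically defined at the
boundary. Multiplication and the two projections from the manifold of
composable pairs all map it to itself. Lift $E$ along multiplication to a
b-vector field which is the b-normal field at the boundary; its fibre
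divergence vanishes there. It follows that $\delta E(a,a')$ in \eqref{A1} is
the push-forward of $x_H$ times a b-differential operator applied to
$a\otimes a'.$ Hence
\[
\iota_EC_j\subset C_j,\qquad\iota_{\delta E}C_j\subset C_{j'}.
\]

Secondly, consider the sum of the copies of $E$ on the factors of $G^{k+1}.$
Along $N_k(G),$ and modulo $x_H,$ it commutes with $T$ in \eqref{E5} and agrees
with the b-normal field of $N_k(G).$ Integration by parts then shows that,
modulo $C_{j'},$ the operator $L_E+j_H$ lowers the degree in $\log x_H.$ In
particular it maps terms free of $\log x_H$ into $C_{j'}.$

Now add $j_H^{-1}\iota_E\theta$ to $\Theta.$ Since
$(b+B)\theta=-(b+B)\varphi^\tau,$ formula \eqref{A1} shows that $\theta$ is
replaced by
\[
j_H^{-1}\Big((L_E+j_H)\theta+\iota_{\delta E}\theta
+\iota_E(b+B)\varphi^\tau\Big).
\]
The last two terms lie in $C_{j'},$ because $C_0\subset C_{j'}.$ The new
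cochain is constructible. It is still in $F_1,$ because $E$ is tangent to the
units and so lifts to the total space of the family $G_t.$ After finitely many
repetitions $\theta\in C_{j'},$ and the result follows by induction on $j.$
\end{proof}

Extend $\theta$ to $\cS$ as follows. In each component multiply the first
argument by $x^z,$ and take the constant term of the Laurent series at $z=0.$
Call the result $\widehat\theta,$ and set
\begin{equation}
\widehat\varphi=\varphi^\tau+\widehat\theta,\qquad\chi=(b+B)\widehat\varphi.
\label{E7}\end{equation}
The same regularization, applied to the trace itself, is the one used at the
boundary in \cite{MN}. It produces a cocycle involving Taylor coefficients at
$\pa X.$ Proposition~\ref{P3} removes these.

\begin{proposition}\label{P4}
The cochain $\chi$ descends to an odd periodic cyclic cocycle on $\cS_\pa.$ If
$X$ is a manifold with boundary and $G_\pa=G|_{\pa X},$ then
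$\chi\in F_0C(G_\pa),$ with leading term $\pm\varphi_{\tau|\pa X}.$
\end{proposition}

\begin{proof}
Clearly $\chi$ is a cocycle. We must show that it vanishes when some argument
$a_i$ vanishes on $\pa G.$ By (1) and Lemma~\ref{L6} we may take all the
arguments to have compact support. Since $\theta\in C_0,$ each term of $\chi$
is then the constant term of an integral
\begin{equation}
\int_{N_k(G)}x^z(\log x)^l\,T_z(a_0\otimes\dots\otimes a_k)\,\mu,
\label{E8}\end{equation}
with $T_z$ b-differential and holomorphic in $z.$ All b-derivatives of $a_i$
are $O(\prod x_H),$ so these integrals converge at $z=0.$ The bound is uniform
in $\epsilon$ if $a_i$ is multiplied by $\prod\phi(x_H/\epsilon),$ where $\phi$
vanishes near $0$ and is $1$ near infinity. For the truncated argument $\chi$
vanishes, since $\varphi^\tau+\theta$ is a cocycle in the interior. Dominated
convergence gives the first statement.

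Suppose that $\pa X$ is smooth. For large $\operatorname{Re}z,$ integrate by
parts in \eqref{E8} to put each $T_z$ in normal form. The sum of the
$(\log x)^lT_0$ is the normal form of $\chi$ in the interior, so it is zero.
What remains is divisible by $z.$ So only the pole of the integral at $z=0$
contributes to the constant term. The coefficients of this pole are integrals
over $N_k(G_\pa)$ of tangential derivatives of the arguments, and thus
$\chi\in C(G_\pa).$

Finally $\widehat\theta_t=O(t),$ by \eqref{E1} and the fact that
$\theta\in F_1.$ Hence $\chi_t\to(b+B)\varphi_\tau.$ By Stokes' theorem this is
$\pm\varphi_{\tau|\pa X},$ the sign being fixed by the convention for orienting
the boundary.
\end{proof}

The system $o$ is trivial over $X,$ since $A\simeq TX$ over the interior. The
same is true for any Morita equivalent groupoid. So $1$ is a class in
$H^0(BG_\pa;o).$

\begin{proposition}\label{P5}
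If $X$ is a manifold with boundary and $G$ has a finite dimensional model, then
$\chi$ can be chosen to represent $\pm\Phi(1)\in\HPu^*(G_\pa).$
\end{proposition}

\begin{proof}
The model $Z$ has boundary $f^{-1}(\pa X),$ which is a model for $G_\pa.$ The
Morita equivalences between $G,$ $G[Z]$ and $G_Y$ define a groupoid over
$X\sqcup Z\sqcup Y.$ Its interior is a pair groupoid, and its trace has the
same order of pole as that of $G.$

Carry out the constructions of Propositions~\ref{P3} and \ref{P4} on this
groupoid, using over $X$ the given $E_H$ and compactly supported lifts. Over
$Z$ and $Y$ the cochains need only be defined on compactly supported kernels,
so locally finite partitions of unity suffice. The primitive of $\omega-\tau$
is found by integration in a collar, so the orders of poles and logarithms
remain bounded.

We obtain a cocycle over $\pa X\sqcup\pa Z\sqcup\pa Y$ whose restriction to
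$G_\pa$ is a choice of $\chi.$ By Proposition~\ref{P4}, its restriction to
$G_Y|_{\pa Y}$ has $\kappa=\pm\Td(A_Y\otimes\CC).$ This is the definition of
$\pm\Phi(1).$
\end{proof}

For the cusp calculus with connected boundary, $G_\pa$ is Morita equivalent to
$\RR.$ So $\HPu^*(G_\pa)$ is spanned by $\Phi(1),$ which is the class of the
winding number cocycle $\pm(2\pi i)^{-1}\int_\RR\Tr(\hat a_0\,d\hat a_1).$ This
is the cocycle underlying the eta invariant in \cite{MN}.

\section{Index formula\label{S7}}

Let $P\in\Psi^m(G)+\cS$ act between sections of two vector bundles. It is
{\em fully elliptic} if it is elliptic and has a parametrix
$Q\in\Psi^{-m}(G)+\cS$ whose remainders lie in $\cS$ and have kernels in
$\dCI(X^2).$ It is then Fredholm on $\dCI(X).$

Let $P_0$ be a quantization of $\sigma(P)$ on the groupoid $G_0=A,$ and let
$Q_0$ be a symbolic parametrix for it. Extend these to smooth compactly
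supported families $P_t,$ $Q_t$ on $G_t,$ $0\le t\le1,$ with $Q_t$ a symbolic
parametrix for $P_t$ and with $P-P_1\in\cS.$ Then also $Q-Q_1\in\cS.$ For
$1\le t\le2,$ interpolate linearly between $(P_1,Q_1)$ and $(P,Q).$ Let $e_t$
be the resulting path of idempotents \eqref{A3}.

The form $\ch\hat e_0$ represents $\ch\sigma(P)$ and is constructed from the
principal symbol. The restriction $e^\pa_t$ of the path to $\pa G$ is
constructed from the boundary values of the $P_t$ and $Q_t.$ It joins the
symbol over $\pa X$ to a constant idempotent, by way of the normal operator of
$P$ and its inverse.

\begin{Itheorem}
Let $X$ and $G$ be as in Section~\ref{S6}, with corners of any codimension,
and let $\cS$ be admissible. For every fully elliptic $P,$
\begin{equation}
\Ind P=\int_{A^*}\tau\wedge\ch\hat e_0-\tfrac12\eta(P),\qquad
\eta(P)=-2\int_0^2\chi\big(\tch(e^\pa_t)\big)\,dt,
\label{E9}\end{equation}
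and the last integral converges absolutely.
\end{Itheorem}

\begin{proof}
For $0<t\le2,$ regard $e_t$ as an idempotent over $\cS$ and put
$u(t)=\widehat\varphi(\ch e_t).$ By \eqref{A2}, \eqref{E7} and
Proposition~\ref{P4},
\[
u'(t)=\chi\big(\tch(e_t)\big)=\chi\big(\tch(e^\pa_t)\big).
\]

By \eqref{E1}, $u$ is smooth down to $t=0,$ so $u'$ is bounded. Since
$\widehat\theta_t=O(t)$ and $\varphi^\tau_t\to\varphi_\tau,$
\[
u(0)=\varphi_\tau(\ch e_0)=\int_{A^*}\tau\wedge\ch\hat e_0.
\]
In this formula $\ch\hat e_0$ is the closed form obtained from the cycle
$\ch e_0$ by the map $a_0\otimes\dots\otimes a_k\mapsto
\gamma_k\hat a_0\,d\hat a_1\cdots d\hat a_k.$

The non-scalar entries of $e_2$ are flat. So $\ch e_2$ is a cycle over the
ideal of flat kernels, on which $\widehat\varphi=\Tr+(b+B)\Theta$ by
\eqref{E6} and Lemma~\ref{L6}. Therefore
\[
u(2)=\Tr(1-QP)^2-\Tr(1-PQ)^2=\Ind P.
\]
Integration of $u'$ from $0$ to $2$ gives \eqref{E9}.
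\end{proof}

The cocycle $\chi$ is independent of $P,$ of its order and of the bundles. It
depends on the connection defining $\tau$ and on the choices made in
Proposition~\ref{P3}. So $\eta(P)$ need not be a spectral invariant.

\appendix
\section{Cyclic cochains}

For an algebra $\mathcal B$ with unitization $\widetilde{\mathcal B},$ the
$k$-cochains are the linear forms on
$\widetilde{\mathcal B}\otimes\mathcal B^{\otimes k},$ or on $\mathcal B$ if
$k=0.$ They carry the operators $b$ and $B$ \cite{Co}. The $b$ complex is the
cone of the map $1-\lambda$ from the $b$ complex to the $b'$ complex of
multilinear forms on $\mathcal B,$ where $\lambda$ is the signed cyclic
permutation.

For a subquotient $C$ of the cochain complex, $\HP^*(C)$ is the cohomology of
$b+B$ on the direct sum of the $C^k.$ It commutes with increasing unions, and
short exact sequences give long ones. It vanishes if $(C,b)$ is acyclic, since
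the top component of a cocycle can then always be removed.

Let $E$ be any linear operator on $\mathcal B,$ and set
$\delta E(a,a')=E(aa')-E(a)a'-aE(a').$ Let $L_E$ apply $E$ to each argument in
turn and sum the results. The Cartan homotopy formula \cite{Go,Ge} is
\begin{equation}
(b+B)\iota_E+\iota_E(b+B)=L_E+\iota_{\delta E}.
\label{A1}\end{equation}
Here $\iota_E$ is a finite signed sum of operations of the following kind:
apply $E$ to one argument, and then either multiply two neighbors, or permute
cyclically and insert the unit. The operator $\iota_{\delta E}$ is formed in
the same way, with $\delta E$ applied to two adjacent arguments.

An idempotent matrix $e$ over $\widetilde{\mathcal B}$ has a Chern character
$\ch e.$ This is a cycle whose component of degree $0$ is the matrix trace of
the non-scalar part of $e.$ For a smooth path with constant scalar part,
\begin{equation}
\frac d{dt}\ch e_t=(b+B)\tch(e_t),
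\label{A2}\end{equation}
where each component of $\tch(e_t)$ is a universal expression, polynomial in
$e_t$ and linear in $\dot e_t$ \cite{LMP}. An even cocycle is paired with
$\ch e.$ An odd cocycle is paired with the integral of $\tch$ over a loop. Both
pairings are invariant under smooth homotopy.

If $Q$ is a parametrix for $P,$ with $S_0=1-QP$ and $S_1=1-PQ,$ then the index
is the class of the idempotent \cite{CM}
\begin{equation}
e=\begin{pmatrix}S_0^2&S_0(1+S_0)Q\\ S_1P&1-S_1^2\end{pmatrix}
\quad\text{relative to}\quad\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\label{A3}\end{equation}
When $P$ acts between non-trivial bundles, add complementary bundles. Extend $e$
by $0$ on the complement of the first and by $1$ on the complement of the
second. It is then a matrix with constant scalar part.

\end{document}
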